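\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem*{nonumberquestion}{Question}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\kk}{\Bbbk}
\newcommand{\fol}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\hq}{/\!\!/}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Prim}{Prim}
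\DeclareMathOperator{\ad}{ad}

\title[Ellipticity of leaves]{On the ellipticity of leaves of singular Riemannian foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how the topology of a compact manifold $M$ constrains the leaves of a singular Riemannian foliation $(M,\fol)$. We prove that the inclusion of any leaf has finite dimensional kernel on the higher rational homotopy groups, so that the leaves are rationally elliptic whenever $M$ is. Over an arbitrary field, the kernel in loop space homology is an elliptic Hopf algebra, and we give a sharp bound on its growth. If $\fol$ is closed and $M$ has a finite nilpotent cover, we prove that every leaf has one too. It follows that a question of Grove, Wilking and Yeager on the topology of leaves is equivalent to the Bott--Grove--Halperin Conjecture.
\end{abstract}

\maketitle

\section{Introduction}

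An orbit of a compact Lie group is a homogeneous space, and this puts strong restrictions on its homotopy type. In particular it is \emph{rationally elliptic}, by which we mean that $\bigoplus_{j\geq 2}\pi_j\otimes\Q$ is finite dimensional. This fact is a basic ingredient in the known symmetric cases of the Bott--Grove--Halperin Conjecture, which predicts that closed, simply connected manifolds of almost non-negative curvature are rationally elliptic (cf.\ \cite{GH87}, \cite{GWY19}, \cite{KSR23}).

The leaves of a singular Riemannian foliation need not be homogeneous, and much less is known about them. Problem 4.8 of Grove, Wilking and Yeager \cite{GWY19} asks the following.

\begin{nonumberquestion}
Suppose that a closed (simply connected) manifold of almost non-negative curvature carries a singular Riemannian foliation with closed leaves. Does each leaf have a finite cover which is nilpotent and rationally elliptic?
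\end{nonumberquestion}

Building on work of Galaz-Garc\'ia and Radeschi \cite{GGR15}, Khalili Samani and Radeschi \cite{KSR22} settled the nilpotency part for simply connected manifolds, with no curvature assumption. They also showed that the leaves inherit virtual nilpotency of the fundamental group from the ambient manifold. They left the ellipticity part open, pointing out that it implies the Bott--Grove--Halperin Conjecture. As far as we know, ellipticity of the leaves was open even for foliations of round spheres.

Our first result shows that the ambient manifold is the only possible obstruction.

\begin{maintheorem}\label{main:rational}
Let $L$ be any leaf of a singular Riemannian foliation on a compact Riemannian manifold $M$. Then the kernel of
\[
\bigoplus_{j\geq 2}\pi_j(L)\otimes\Q\longrightarrow\bigoplus_{j\geq 2}\pi_j(M)\otimes\Q
\]
is finite dimensional, and its part in odd degrees has dimension at most $\frac12\dim L$. In particular, if $M$ is rationally elliptic then so is every leaf.
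\end{maintheorem}

We add some comments on the statement:
\begin{enumerate}
\item There is no assumption on the curvature or on the fundamental groups, and the leaves need not be closed. The bound $\frac12\dim L$ is attained (Example \ref{E:sharp}).
\item The theorem applies to spheres, compact Lie groups and their biquotients, with arbitrary metrics. For instance, the connected sum of three copies of $\mathbb{CP}^2$ is never a leaf in such a space.
\item Apart from orbits, the closest earlier results concern foliations of codimension one, treated by Grove and Halperin \cite{GH87}, and fibers of fibrations, for which the finiteness follows from the theorem of F\'elix and Halperin on Gottlieb groups \cite{FH82}.
\end{enumerate}

Theorem \ref{main:rational} is the characteristic zero case of our second result. Following F\'elix, Halperin and Thomas \cite{FHT91}, a graded, connected, cocommutative Hopf algebra is \emph{elliptic} if it is finitely generated and nilpotent or, equivalently, finitely generated and of polynomial growth. We write $\tilde X$ for the universal cover of $X$.

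\begin{maintheorem}\label{main:fields}
Let $L$ be any leaf of a singular Riemannian foliation on a compact Riemannian manifold $M$, and let $\kk$ be any field. Then the Hopf kernel of
\[
H_*(\Omega\tilde L;\kk)\longrightarrow H_*(\Omega\tilde M;\kk)
\]
is elliptic. Its Hilbert series has the form $f(t)/\prod_{i=1}^r(1-t^{d_i})$, with $f$ a polynomial and $r\leq\frac12\dim L$. In particular, there is a constant $C$ such that, for all $n\geq1$,
\[
\sum_{j\leq n}\dim H_j(\Omega\tilde L;\kk)\leq C\,n^{r}\sum_{j\leq n}\dim H_j(\Omega\tilde M;\kk).
\]
\end{maintheorem}

Thus both polynomial and subexponential growth of loop space homology pass from $M$ to the leaves, in every characteristic.

Our third result extends both Theorem A of \cite{KSR22} and the corollary on almost non-negative curvature obtained there. Recall that a space is \emph{nilpotent} if its fundamental group is nilpotent and acts nilpotently on each higher homotopy group.

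\begin{maintheorem}\label{main:nilpotent}
Let $\fol$ be a closed singular Riemannian foliation on a compact Riemannian manifold $M$. If some finite cover of $M$ is a nilpotent space, then the same holds for every leaf of $\fol$.
\end{maintheorem}

By Kapovitch, Petrunin and Tuschmann \cite{KPT10}, closed manifolds of almost non-negative curvature satisfy the hypothesis of Theorem \ref{main:nilpotent}. Together with Theorem \ref{main:rational}, this gives:

\begin{maincorollary}\label{main:corollary}
Let $\fol$ be a closed singular Riemannian foliation on a closed, almost non-negatively curved manifold $M$. Then every leaf has a finite nilpotent cover, and this cover is rationally elliptic if $M$ is.
\end{maincorollary}

Since $M$ is the leaf of a trivial foliation, the Question has a positive answer for a given $M$ if and only if $M$ is rationally elliptic. The Question for simply connected manifolds is therefore \emph{equivalent} to the Bott--Grove--Halperin Conjecture. We do not prove the conjecture itself.

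The proofs use Morse theory of geodesics perpendicular to the leaves. This goes back to Bott and Samelson \cite{BS58}, and has been used in related settings in \cite{Now08}, \cite{GWY19} and \cite{KSR23}. Here we let both endpoints move in principal leaves, so that each critical manifold is the graph of a diffeomorphism. As a result, the homology of $\Omega M$ is built from bimodules over $H_*(\Omega\tilde L)$ which are free of rank one on either side. The main point is that attaching such a bimodule enlarges the Hopf kernel only by an elliptic Hopf algebra. A variant of the depth arguments of \cite{FHJLT88}, \cite{FHLT89} and \cite{FHT91} then shows that the kernel eventually stops growing.

Section \ref{S:preliminaries} contains the background on foliations and Hopf algebras. Section \ref{S:paths} describes the space of paths between two leaves. Theorems \ref{main:rational} and \ref{main:fields} are proved in Section \ref{S:loops}, and Theorem \ref{main:nilpotent} in Section \ref{S:nilpotent}. The appendix supplies a proof of the facts on elliptic Hopf algebras that we use.

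\section{Preliminaries}\label{S:preliminaries}

\subsection{Singular Riemannian foliations}\label{SS:srf}

Throughout, $M$ is a compact, connected Riemannian manifold without boundary and $\fol$ is a singular Riemannian foliation on it \cite{Mol88}. Thus $M$ is partitioned into connected immersed submanifolds, whose tangent spaces are spanned by a family of smooth vector fields, and a geodesic which is perpendicular to one leaf is perpendicular to every leaf that it meets. We call $\fol$ \emph{closed} if its leaves are compact.

Assume that $\fol$ is closed, and let $M_0$ be the union of the leaves of maximal dimension. Its complement is a union of strata of codimension at least two. A leaf in $M_0$ is \emph{principal} if it has trivial holonomy. The principal leaves fill an open dense set $M_{\rm pr}$, and they are the fibers of a proper Riemannian submersion $\pi:M_{\rm pr}\to M_{\rm pr}/\fol$ onto a connected manifold.

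Every normal vector of a principal leaf $L_0$ extends uniquely to a \emph{basic} normal field $X$ along $L_0$, that is, one for which $d\pi(X)$ is constant. By the equifocality theorem of Alexandrino and T\"oben \cite{AT08}, the points $\exp_x X(x)$, $x\in L_0$, all lie in one leaf.

We will need two facts about foliations which are not closed:
\begin{enumerate}
\item The leaf closures form a closed singular Riemannian foliation \cite{AR17}, and $\fol$ restricts to a regular Riemannian foliation on each of them \cite{Mol88}.
\item Given a regular Riemannian foliation on a compact manifold $N$, let $\Pi$ be its homotopy groupoid, that is, the space of leafwise paths modulo leafwise homotopies fixing the endpoints. Then the initial point map $\Pi\to N$ is a locally trivial fiber bundle (\cite{AC89}, cf.\ \cite{Win83}).
\end{enumerate}

\subsection{Slice Theorem}\label{SS:slice}

Let $L$ be a leaf of a closed foliation $\fol$, and let $x\in L$. By the Slice Theorem of Mendes and Radeschi \cite{MR19}, there are a compact group $H\subseteq \mathrm{O}(\nu_xL)$, a principal $H$-bundle $P\to L$ and an $H$-invariant singular Riemannian foliation $\fol_x$ of $\nu_xL$, such that near $L$ the foliation $\fol$ is modeled on $P\times_H\fol_x$.

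Consequently, if $L_0$ is a principal leaf close to $L$, the foot-point projection $p:L_0\to L$ is a fiber bundle with compact fibers, and $P\to L$ factors through $p$. After replacing $P$ by a component and $H$ by its stabilizer, we may take $P$ to be connected in this factorization. The map $p$ is homotopic in $M$ to the inclusion of $L_0$, and it is a diffeomorphism if $L$ is principal.

\subsection{Hopf algebras}\label{SS:hopf}

Theorem \ref{main:fields} is insensitive to field extensions, so we fix a prime field $\kk$. All Hopf algebras are graded, connected and cocommutative over $\kk$, but not necessarily of finite type. We write $A^+$ for the augmentation ideal, $S$ for the antipode, $\Delta a=\sum a'\otimes a''$ for the coproduct, $\Prim(A)$ for the primitive elements, and $A^{\#}$ for the graded dual, placed in non-positive degrees. The symbol $\pm$ stands for the Koszul sign in formulas such as $\ad(a)x=\sum\pm a'xS(a'')$.

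The following facts are standard \cite{MM65}.
\begin{enumerate}
\item[(H1)] Let $K\subseteq A$ be a Hopf subalgebra, let $\bar A=A/K^+A$, and let $\rho:A\to A\otimes\bar A$ be induced by $\Delta$. Then $A\cong K\otimes\bar A$ as a left $K$-module and right $\bar A$-comodule, and $K=\{a\mid\rho(a)=a\otimes1\}$. In particular, $A$ is free over $K$ on either side, and $K$ is determined by $K^+A$.
\item[(H2)] Every Hopf ideal of $A$ has the form $K^+A$ for a Hopf subalgebra $K$. Such a $K$ is called \emph{normal}, and one writes $A\hq K=A/K^+A$. If the ideal is the kernel of a morphism, $K$ is the \emph{Hopf kernel} of that morphism.
\item[(H3)] If $m(n)=\dim\Prim(A)_{\leq n}$ is finite for all $n$, then
\[
2^{m(n)}\leq\dim A_{\leq n\,m(n)}\qquad\text{and}\qquad \dim A_{\leq n}\leq (n+1)^{m(n)}.
\]
Indeed, the ordered square-free monomials in linearly independent primitives are linearly independent, while the dual of $A$ is a graded commutative algebra with $m(n)$ generators up to degree $n$.
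\end{enumerate}

\begin{definition}
A Hopf algebra $G$ is \emph{elliptic} if it is finitely generated as an algebra and $\dim G_{\leq n}$ is bounded by a polynomial in $n$.
\end{definition}

Quotients of elliptic Hopf algebras are elliptic. By (H1), if $K$ is normal in $G$ and both $K$ and $G\hq K$ are elliptic, then so is $G$. We will use this in the following form.

\begin{lemma}\label{L:extension}
Let $K\subseteq K'$ be normal Hopf subalgebras of $A$, and let $\bar A=A\hq K$. Suppose that the image of $K'^+A$ in $\bar A$ is $U^+\bar A$, for a Hopf subalgebra $U\subseteq\bar A$. If $K$ and $U$ are elliptic, then so is $K'$.
\end{lemma}

\begin{proof}
By (H1), the image $K'\hq K$ of $K'$ in $\bar A$ equals $U$.
\end{proof}

The next proposition is essentially due to F\'elix, Halperin and Thomas \cite{FHT89}, \cite{FHT91}. A proof is given in Appendix \ref{A:elliptic}.

\begin{proposition}\label{P:elliptic}
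Let $G$ be a finitely generated Hopf algebra such that $\log\dim G_{\leq n}=o(\sqrt n)$. Then:
\begin{enumerate}
\item $G$ is elliptic, and left and right Noetherian.
\item The Hilbert series of $G$ is $h_G(t)=f(t)/\prod_{i=1}^{r}(1-t^{d_i})$, where $f$ is a polynomial with non-negative coefficients.
\item Put $r(G)=r$ and $a(G)=\deg f-\sum d_i$. Then $\Tor^G(\kk,G^\#)$ is one dimensional, of homological degree $r(G)$ and internal degree $-a(G)$.
\end{enumerate}
\end{proposition}

It follows that a Hopf subalgebra $U$ of an elliptic Hopf algebra $G$ is elliptic. In fact, $U^+/(U^+)^2\cong U^+G\otimes_G\kk$ by (H1), and this space is finite dimensional because $G$ is Noetherian.

\section{Paths between leaves}\label{S:paths}

In this section $\fol$ is closed. Given leaves $L_0$ and $L$, we denote by $\PP$ the Hilbert manifold of $H^1$-paths $c:[0,1]\to M$ from $L_0$ to $L$, and by $(e_0,e_1):\PP\to L_0\times L$ the endpoint fibration.

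\begin{proposition}\label{P:morse}
Let $L$ be a leaf of $\fol$. For a dense set of principal leaves $L_0$, the following hold:
\begin{enumerate}
\item The energy is a Morse--Bott function on $\PP$, with finitely many critical manifolds below any level.
\item For every connected critical manifold $C$, the map $e_0:C\to L_0$ is a diffeomorphism.
\item If $L$ is principal, then $e_1:C\to L$ is a diffeomorphism as well.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\exp^\perp:\nu L\to M$ be the normal exponential map. Sard's Theorem, applied to $\pi\circ\exp^\perp$ on the preimage of $M_{\rm pr}$, shows that $\exp^\perp$ is transverse to a dense set of principal leaves. Let $L_0$ be one of them.

The critical points of the energy are the geodesics perpendicular to $L_0$ and $L$. Let $c$ be one, and extend $c'(0)$ to a basic field $X$ along $L_0$. By equifocality, each geodesic $c_x(t)=\exp_x(tX(x))$, $x\in L_0$, ends on $L$, and it does so perpendicularly. Thus $C=\{c_x\mid x\in L_0\}$ is a smooth section of $e_0$ consisting of critical points. The critical set is the disjoint union of such sections.

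The map $\sigma:L_0\to\nu L$ given by $\sigma(x)=-c_x'(1)$ satisfies $\exp^\perp\circ\,\sigma=\mathrm{id}$. Hence the image of $d\exp^\perp$ at $\sigma(x)$ contains $T_xL_0$, and by transversality it is all of $T_xM$. In other words, $x$ is not a focal point of $L$ along $c_x$. It follows that the critical points starting at a given $x$ are isolated, so only finitely many of them lie below any level. It also follows that the Hessian is non-degenerate on $\ker de_0$. Since $T_{c_x}\PP=T_{c_x}C\oplus\ker de_0$, the null space of the Hessian is exactly $T_{c_x}C$. This proves (1) and (2).

If $L$ is principal, we can also extend $-c'(1)$ to a basic field along $L$. This gives a connected family of critical points through $c$, which is a smooth section of $e_1:C\to L$. As $C$ and $L$ are closed connected manifolds of the same dimension, the section is a diffeomorphism.
\end{proof}

The energy on $\PP$ satisfies the Palais--Smale condition \cite{Gro73}. By Morse--Bott theory \cite{Mey67}, we obtain an exhaustion by sublevel sets
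\begin{equation}\label{eq:filtration}
\emptyset=\PP_0\subseteq\PP_1\subseteq\PP_2\subseteq\cdots\subseteq\PP
\end{equation}
in which $\PP_j$ is obtained from $\PP_{j-1}$, up to homotopy equivalence, by attaching finitely many disk bundles along their sphere bundles. The zero sections of these bundles are the critical manifolds.

\section{The loop spaces of leaves}\label{S:loops}

Throughout this section, homology is taken with coefficients in $\kk$. We begin with two lemmas on Hopf algebras, and then treat in turn principal leaves, arbitrary leaves of closed foliations, and non-closed leaves.

\subsection{Attaching one cell}

The first lemma is the algebraic counterpart of passing one critical manifold.

\begin{lemma}\label{L:cell}
Let $A$ be a Hopf algebra, and let $D$ be a connected graded coalgebra with group-like element $y\in D_0$. Suppose that $D$ is an $A$-bimodule and that the action $A\otimes D\otimes A\to D$ is a map of coalgebras. Assume that:
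\begin{enumerate}
\item $ay=ya$ for all $a\in A$, and $\{a\mid ya=0\}=K^+A$ for an elliptic Hopf subalgebra $K$.
\item $z\in D$ is primitive, of positive degree, and there is a Hopf algebra automorphism $\theta$ of $A$ with $az=(-1)^{|a||z|}z\,\theta(a)$ for all homogeneous $a$.
\end{enumerate}
Then $\{a\mid ya\in zA\}=K'^+A$ for an elliptic Hopf subalgebra $K'$.
\end{lemma}

\begin{proof}
By (1), $K$ is normal, and we may identify $yA\subseteq D$ with $\bar A=A\hq K$, both as a coalgebra and as a bimodule. We write $\bar a=ya$. Since $z$ is primitive,
\begin{equation}\label{eq:coproduct}
\Delta(za)=\sum za'\otimes \bar a''+\sum\pm\,\bar a'\otimes za''.
\end{equation}
Define
\[
\mathfrak b=\{a\in A\mid za\in\bar A\},\qquad \mathfrak a=\mathfrak b\cap K,\qquad W=z\mathfrak a=zK\cap\bar A.
\]
Here $\mathfrak b$ is a right ideal of $A$ and $\mathfrak a$ is a right ideal of $K$.

\smallskip
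\textbf{Step 1:} $zA\cap\bar A=W\bar A$. It suffices to prove that $\mathfrak b=\mathfrak aA$. If $a\in\mathfrak b$, then $\Delta(za)\in\bar A\otimes\bar A$. Reducing the first factor of \eqref{eq:coproduct} modulo $\bar A$, we find $\rho(a)\in\mathfrak b\otimes\bar A$. Therefore $\mathfrak b/\mathfrak aA$ is a subcomodule of $A/\mathfrak aA$, and the latter is isomorphic to $(K/\mathfrak a)\otimes\bar A$ by (H1).

Suppose that $\mathfrak b/\mathfrak aA$ is not zero, and let $x$ be a non-zero element of least degree. Then $\rho(x)=x\otimes1$, so $x$ lies in $(K/\mathfrak a)\otimes 1$. Thus $x$ is represented by an element of $K\cap\mathfrak b=\mathfrak a$, a contradiction.

\smallskip
\textbf{Step 2:} $W$ is a finite dimensional subspace of $\Prim(\bar A)$. Since $yK^+=0$, Equation \eqref{eq:coproduct} shows that $zc$ is primitive for every $c\in K$. Moreover $WK^+\subseteq\bar AK^+=0$, so $W$ is a quotient of $\mathfrak a/\mathfrak aK^+$. This is finite dimensional because $K$ is Noetherian.

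\smallskip
\textbf{Step 3:} The Hopf subalgebra $U\subseteq\bar A$ generated by $W$ is elliptic. If $z\in\bar A$, then $W=\kk z$ and the claim is clear. Assume that $z\notin\bar A$. Apply $\Delta$ to the identity in (2), and project the first factor onto the part of $D/\bar A$ of degree $|z|$. After cancelling the sign, this gives $[z]\otimes ay=[z]\otimes y\theta(a)$, that is,
\[
\overline{\theta(a)}=\bar a\qquad\text{for all }a\in A.
\]
Now let $w=zc\in W$, with $c\in\mathfrak a$, and let $a\in A$. By (2),
\[
\ad(\bar a)w=\sum\pm a'zcS(a'')=(-1)^{|a||z|}zc_1,\qquad c_1=\sum\pm\theta(a')\,c\,S(a'').
\]
The map $\rho$ is multiplicative and $\rho(c)=c\otimes1$. Writing $\sum a_1\otimes\cdots\otimes a_4$ for the iterated coproduct of $a$, we obtain
\[
\rho(c_1)=\sum\pm\,\theta(a_1)\,c\,S(a_4)\otimes\bar a_2S(\bar a_3)=c_1\otimes1.
\]
Hence $c_1\in K$, and $\ad(\bar a)w\in zK\cap\bar A=W$. In particular, $W$ is closed under graded commutators. So $U$ is spanned by the ordered monomials in a finite basis of $W$, and it has polynomial growth.

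\smallskip
Finally, $zA\cap\bar A$ is a two-sided ideal of $\bar A$ by (2), and it equals $U^+\bar A$ by Step 1. Its preimage $\{a\mid ya\in zA\}$ is thus a Hopf ideal $K'^+A$, and $K'$ is elliptic by Lemma \ref{L:extension}.
\end{proof}

\subsection{Unions of elliptic Hopf algebras}

The second lemma allows us to pass infinitely many critical manifolds. For spaces of finite type, it belongs to the theory of Hopf algebras of finite depth developed in \cite{FHLT89} and \cite{FHT91}. The universal cover of a leaf may have infinite Betti numbers, so we give a direct argument.

\begin{lemma}\label{L:union}
Let $X$ be a simply connected manifold, not necessarily compact, and let $K$ be a normal Hopf subalgebra of $A=H_*(\Omega X)$. If $K$ is a directed union of elliptic Hopf subalgebras, then $K$ is elliptic and $r(K)\leq\frac12\dim X$.
\end{lemma}

\begin{proof}
Let $m\leq\dim X$ be the largest integer with $H_m(X)\neq0$. We first claim that
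\begin{equation}\label{eq:depth}
\Tor_i^A(\kk,A^\#)\neq0\qquad\text{for some }i\leq m/2.
\end{equation}
The cobar construction \cite{Ada56} provides a non-negatively graded chain algebra $\mathcal A$ with $\mathcal A_0=\kk$ and $H_*(\mathcal A)=A$, whose bar construction has homology $H_*(X)$. For a left differential $\mathcal A$-module $V$, let $\mathcal B(V)$ denote the bar construction of $\mathcal A$ with coefficients in $\kk$ and $V$.

The degree zero part $\kk$ of $\mathcal A^\#$ is a submodule, and $V=\mathcal A^\#/\kk$ lives in negative degrees. The module $V$ is the union of its truncations $\tau_{\geq-j}V$. Each of these has a finite filtration whose quotients are quasi-isomorphic to trivial modules in a single negative degree. Therefore $H_n(\mathcal B(V))=0$ for $n\geq m$, and $H_m(X)=H_m(\mathcal B(\kk))$ injects into $H_m(\mathcal B(\mathcal A^\#))$.

Every letter in the bar construction has degree at least two. Hence $\mathcal B(\mathcal A^\#)$ has a non-zero homology class represented by words of length at most $m/2$. The filtration by word length is bounded below and exhaustive, so its spectral sequence converges. The second page is $\Tor^A(\kk,A^\#)$, and \eqref{eq:depth} follows.

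By \eqref{eq:depth} and the Hochschild--Serre spectral sequence
\[
\Tor_p^{A\hq K}\big(\kk,\Tor_q^K(\kk,A^\#)\big)\Longrightarrow\Tor^A_{p+q}(\kk,A^\#),
\]
there is a non-zero class in $\Tor^K_q(\kk,A^\#)$ for some $q\leq m/2$, say of internal degree $e$. Since $\Tor$ commutes with directed unions of algebras, this class comes from $\Tor_q^G(\kk,A^\#)$ for all sufficiently large members $G$ of the given family.

For such a $G$, (H1) shows that $A^\#$ is a product of copies of $G^\#$, shifted by non-positive degrees. As $G$ is Noetherian, $\kk$ has a resolution by finitely generated free $G$-modules, and so $\Tor^G(\kk,-)$ commutes with products. Proposition \ref{P:elliptic} now gives
\[
r(G)=q\qquad\text{and}\qquad a(G)\leq -e.
\]
Let $G\subsetneq G'$ be two such members. By (H1), $h_{G'}/h_G$ is a non-constant power series with non-negative integer coefficients. It stays bounded as $t\to1^-$, because $r(G)=r(G')$. It is thus a polynomial of positive degree, which means that $a(G')>a(G)$. Since these integers are bounded above by $-e$, the family has a largest member, and this member is $K$.
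\end{proof}

\subsection{Proof of Theorem \ref{main:fields}}

For a leaf $L$, we denote by $K(L)$ the Hopf kernel of $H_*(\Omega\tilde L)\to H_*(\Omega\tilde M)$.

\begin{proposition}\label{P:principal}
If $\fol$ is closed and $L$ is a principal leaf, then $K(L)$ is elliptic.
\end{proposition}

\begin{proof}
Choose $L_0$ as in Proposition \ref{P:morse}. It is diffeomorphic to $L$, so we can regard $\tilde L$ as the universal cover of both leaves. By \cite{Mil56}, there is a principal bundle $E\to\tilde L$ with contractible total space. Its structure group $\GG$ is path connected, and $A:=H_*(\GG)\cong H_*(\Omega\tilde L)$.

Given a space $Z$ with a map to $L_0\times L$, let $\hat Z$ be the pullback to $Z$ of the fiber bundle $E\times E\to L_0\times L$. We let $\GG$ act on $\hat Z$ from the left through the first factor, and from the right through the second one. The coalgebra $H_*(\hat Z)$ then becomes an $A$-bimodule.

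Let us call a space with commuting left and right $\GG$-actions \emph{good} if the homology class $y$ of each of its points has the following properties:
\begin{enumerate}
\item[(a)] There is a Hopf algebra automorphism $\theta_y$ of $A$ with $ay=y\,\theta_y(a)$ for all $a$.
\item[(b)] $\{a\mid ya=0\}=K_y^+A$ for an elliptic Hopf subalgebra $K_y$.
\end{enumerate}
By (a), the ideal in (b) is two-sided, so $K_y$ is normal. Lemma \ref{L:union} therefore shows that an increasing union of good spaces is good, provided that homology commutes with the union. This will be the case for all unions below.

The space $\hat\PP$ is weakly equivalent to the homotopy fiber of $E\to M$, that is, to $\Omega M$. Under this equivalence, a right orbit map $\GG\to\hat\PP$ corresponds to $\Omega\tilde L\to\Omega M$, up to translation. So it is enough to prove that $\hat\PP$ is good.

Pull back the filtration \eqref{eq:filtration}. Up to equivariant weak equivalence, $\hat\PP_j$ is obtained from $\hat\PP_{j-1}$ by attaching countably many disk bundles, one over each component of $\hat C$, for finitely many critical manifolds $C$. We attach them one at a time. It remains to show that if $Y$ is good, and $Y'$ is obtained from $Y$ by attaching one such bundle, then $Y'$ is good.

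Let $\lambda$ be the rank of this bundle and $Y_0$ its zero section. By Proposition \ref{P:morse}, $(e_0,e_1)$ maps $C$ onto the graph of a diffeomorphism $L_0\to L$. Hence $Y_0$ is the preimage in $E\times E$ of the graph of a diffeomorphism of $\tilde L$. Both projections $Y_0\to E$ are then principal $\GG$-bundles, so the left and right orbit maps $\GG\to Y_0$ are weak equivalences. Thus the point class $y_0$ freely generates $H_*(Y_0)$ on either side, and the equation $ay_0=y_0\theta(a)$ defines a Hopf algebra automorphism $\theta$.

The disk bundle is pulled back from the simply connected orbit space $\tilde L$ of $Y_0$, and hence so is a Thom class for it. By the Thom isomorphism, $H_*(Y',Y)$ is a shifted copy of the bimodule $H_*(Y_0)$, generated by the class $\tau$ of one fiber. Put $z=\partial\tau\in H_{\lambda-1}(Y)$. After composing $\theta$ with the automorphism $a\mapsto(-1)^{|a|}a$ if necessary, we have
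\[
az=(-1)^{|a||z|}z\,\theta(a),\qquad \ker\big(H_*(Y)\to H_*(Y')\big)=zA.
\]
Property (a) passes from $Y$ and $Y_0$ to $Y'$. For (b), we distinguish three cases.

\smallskip
\textbf{Case 1:} $\lambda=0$. Then $Y'=Y\sqcup Y_0$, and $K_{y_0}=\kk$.

\smallskip
\textbf{Case 2:} $\lambda=1$. Then $z=y_1-y_2$ is a difference of point classes. If $z=0$, the annihilators do not change. Otherwise two components are joined, and the right annihilator of the new point class is $K_{y_1}^+A+K_{y_2}^+A$. Lemma \ref{L:extension} applies, with $K=K_{y_1}$ and $U$ the image of $K_{y_2}$ in $A\hq K_{y_1}$.

\smallskip
\textbf{Case 3:} $\lambda\geq2$. The bundle is attached to a single component of $Y$. Let $D$ be the homology of this component and $y$ its point class. The class $z\in D$ is spherical, hence primitive. Twisting the left action on $D$ by $\theta_y^{-1}$ replaces $\theta$ by $\theta\circ\theta_y^{-1}$, and achieves $ay=ya$. The right annihilator of $y$ in $H_*(Y')$ is $\{a\mid ya\in zA\}$, so (b) follows from Lemma \ref{L:cell}.
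\end{proof}

Next, we pass to the other leaves of a closed foliation.

\begin{proposition}\label{P:closed}
If $\fol$ is closed, then $K(L)$ is elliptic for every leaf $L$.
\end{proposition}

\begin{proof}
Let $p:L_0\to L$ be the foot-point projection from a nearby principal leaf. It lifts to a fiber bundle $\tilde L_0\to\tilde L$, whose fiber $N$ is a connected manifold, say of dimension $s$. We get a homotopy fibration
\[
\Omega\tilde L_0\longrightarrow\Omega\tilde L\longrightarrow N.
\]
Let $A=H_*(\Omega\tilde L)$, and let $A'\subseteq A$ be the image of $H_*(\Omega\tilde L_0)$. A cohomology class of $\Omega\tilde L$ which vanishes on $A'$ restricts to zero on the fiber. Since $N$ is covered by $s+1$ open sets contractible in $N$, any product of $s+1$ such classes is zero.

Suppose that $x_1,\ldots,x_m\in\Prim(A)$ are homogeneous and linearly independent modulo $A'$. Choose homogeneous cohomology classes $f_i$ vanishing on $A'$, with $f_i(x_j)=\delta_{ij}$. Then $(f_1\cdots f_m)(x_1\cdots x_m)=\pm1$, and so $m\leq s$. Writing $K=K(L)$, we conclude that $\Prim(K\cap A')$ has codimension at most $s$ in $\Prim(K)$.

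Now $K\cap A'$ is the Hopf kernel of $A'\to H_*(\Omega\tilde M)$. Since $p$ is homotopic in $M$ to the inclusion, (H1) shows that $K\cap A'$ is the image of $K(L_0)$. It is therefore elliptic by Proposition \ref{P:principal}. The first inequality in (H3), applied to $K\cap A'$, gives $\dim\Prim(K)_{\leq n}=O(\log n)$. The second one then gives $\log\dim K_{\leq n}=O(\log^2n)$. By Proposition \ref{P:elliptic}, all finitely generated Hopf subalgebras of $K$ are elliptic. As $K$ is their directed union, it is elliptic by Lemma \ref{L:union}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:fields}]
Let $\fol$ be arbitrary, and let $N$ be the closure of $L$. It is a leaf of a closed foliation (Section \ref{SS:srf}), so $K(N)$ is elliptic by Proposition \ref{P:closed}. Let $A=H_*(\Omega\tilde L)$, and let $K_1$ be the Hopf kernel of $A\to H_*(\Omega\tilde N)$.

We claim that $K_1$ is central in $A$. The bundle $\Pi\to N$ of Section \ref{SS:srf} has a section, given by the constant paths. Its pullback to $\tilde L$ is the product bundle $\tilde L\times\tilde L\to\tilde L$ with the diagonal section. Taking based loops fiberwise, we obtain a fibration over $N$ which pulls back to the free loop fibration of $\tilde L$. The holonomy of the latter is the conjugation action of $\Omega\tilde L$ on itself. Hence the adjoint action of $A$ on itself factors through $H_*(\Omega\tilde N)$, and $\ad(K_1^+)=0$. For $c\in K_1$ and $x\in A$ we get $cx=\sum\pm(\ad(c')x)\,c''=\pm xc$, as claimed.

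The finitely generated Hopf subalgebras of $K_1$ are thus graded commutative, hence elliptic, and $K_1$ is elliptic by Lemma \ref{L:union}. The quotient $K(L)\hq K_1$ is a Hopf subalgebra of $K(N)$, so it is elliptic too. Therefore $K(L)$ is elliptic.

The form of its Hilbert series is given by Proposition \ref{P:elliptic}, and $r\leq\frac12\dim L$ by Lemma \ref{L:union}. The last inequality of the theorem follows because $A\cong K(L)\otimes(A\hq K(L))$, and the second factor embeds in $H_*(\Omega\tilde M)$.
\end{proof}

\subsection{Proof of Theorem \ref{main:rational}}

Take $\kk=\Q$, and let $\mathfrak k$ be the kernel of the map of graded Lie algebras $\pi_*(\Omega\tilde L)\otimes\Q\to\pi_*(\Omega\tilde M)\otimes\Q$. This is the kernel in the statement, with degrees lowered by one. By the Milnor--Moore Theorem \cite{MM65}, $K(L)$ is the enveloping algebra of $\mathfrak k$.

By Theorem \ref{main:fields} and (H3), $\mathfrak k$ is finitely generated, say in degrees at most $d$, and $\dim\mathfrak k_{\leq n}=O(\log n)$. Hence $\mathfrak k$ vanishes in some $d$ consecutive positive degrees, and then also in all higher ones. So $\mathfrak k$ is finite dimensional. By the Poincar\'e--Birkhoff--Witt Theorem, $\dim\mathfrak k_{\rm even}=r(K(L))\leq\frac12\dim L$. \qed

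\begin{example}\label{E:sharp}
Consider the action of $\mathrm{SO}(3)^r$ on $\s^{3r}\subseteq(\R^3)^r\oplus\R$. A principal orbit is $L=(\s^2)^r$, and its inclusion is null-homotopic. The kernel on $\pi_3\otimes\Q$ has dimension $r=\frac12\dim L$, and over any field $K(L)$ has Hilbert series $(1-t)^{-r}$. Thus the bounds on the kernels in Theorems \ref{main:rational} and \ref{main:fields} are sharp. Over $\Q$, the kernel is not graded commutative, in contrast with the case of the fiber of a fibration.
\end{example}

\section{Virtually nilpotent manifolds}\label{S:nilpotent}

In this section $\fol$ is closed and homology has integer coefficients. We will use that a connected CW complex $X$ is nilpotent if and only if $\pi_1(X)$ is nilpotent and acts nilpotently on each $H_j(\tilde X)$ \cite[Section II.2]{HMR75}.

\begin{notation}
For a principal leaf $L$, we put $\Gamma=\pi_1(L)$ and $\Lambda=\ker(\Gamma\to\pi_1(M))$. We denote by $\Gamma^2$ the subgroup generated by all squares, which is characteristic and of finite index.
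\end{notation}

\subsection{Known results on the fundamental group}

The following lemma is implicit in the proofs of Theorems A and C of \cite{KSR22}. We recall the argument, since the lemma is not stated there.

\begin{lemma}\label{L:known}
The group $\Lambda$ commutes with $\Gamma^2$ and acts trivially on $\pi_n(L)$ for all $n\geq2$.
\end{lemma}

\begin{proof}
Let $T\subseteq\Gamma$ be the subgroup of elements having both properties. It is invariant under pointed self-homotopy equivalences of $L$. The inclusion of $L$ fits into a homotopy fibration $L\to M_0\to B$, where $B$ is the classifying space of the orbifold $M_0/\fol$ \cite[Section 2.3]{KSR22}. Therefore $\pi_1(M_0)$ acts on $L$ by pointed homotopy classes of equivalences, compatibly with the usual action of $\Gamma$ and with conjugation in $\pi_1(M_0)$. It follows that $T$ contains the kernel of $\Gamma\to\pi_1(M_0)$, and that its image in $\pi_1(M_0)$ is normal.

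By transversality, the kernel of $\pi_1(M_0)\to\pi_1(M)$ is normally generated by small circles around the strata of codimension two. By the Slice Theorem, such a circle can be chosen to be a fiber of a circle bundle whose total space is a principal leaf (cf.\ \cite{GGR15}). Moving this leaf inside $M_{\rm pr}$, we see that the circle is freely homotopic in $M_0$ to the fiber $k\in\Gamma$ of a circle bundle $L\to L'$.

Every element of $\Gamma$ conjugates $k$ to $k^{\pm1}$, so $k$ commutes with $\Gamma^2$. Moreover, $k$ is trivial in $\pi_1(L')$ and $\pi_n(L)\to\pi_n(L')$ is injective for $n\geq2$. Hence $k\in T$. The image of $T$ thus contains the kernel of $\pi_1(M_0)\to\pi_1(M)$, and $\Lambda\subseteq T$.
\end{proof}

\subsection{Proof of Theorem \ref{main:nilpotent}}

For principal leaves, the nilpotent cover can be given explicitly.

\begin{proposition}\label{P:nilpotent}
If $M$ is a nilpotent space and $L$ is a principal leaf, then $\tilde L/\Gamma^2$ is a nilpotent space.
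\end{proposition}

\begin{proof}
By Lemma \ref{L:known}, $\Gamma^2$ is a central extension of a subgroup of $\pi_1(M)$, so it is nilpotent. Likewise $\Lambda\cap\Gamma^2$ is central in $\Lambda$, with abelian quotient. Thus $\Lambda$ is nilpotent and, by the lemma again, $\tilde L/\Lambda$ is a nilpotent space. In particular, $\Lambda$ acts nilpotently on each $H_j(\tilde L)$.

Let $\mathcal N$ be the class of $\Gamma^2$-modules in which every element is killed by some power of the augmentation ideal. Since $\Gamma^2$ is finitely generated, $\mathcal N$ is closed under extensions. It is also closed under submodules, quotients, direct sums, direct limits, and tensor and torsion products over $\Z$.

Let $\mathcal E\to M$ be the fibration whose fiber $F$ over $x$ consists of the paths from $x$ to $L$. Choose $L_0$ close to $L$ as in Proposition \ref{P:morse}, and identify $\pi_1(L_0)$ with $\Gamma$ by the foot-point projection.

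\smallskip
\textbf{Step 1:} $H_*(F)\in\mathcal N$. The restriction of $\mathcal E$ to $L_0$ is $e_0:\PP\to L_0$. If $F_j$ is the homotopy fiber of $e_0|_{\PP_j}$, then $H_*(F)=\varinjlim H_*(F_j)$ as $\Gamma$-modules. Since $e_0$ is a diffeomorphism on each critical manifold, $H_*(F_j,F_{j-1})$ is a direct sum of copies of $\Z$, one for each attached disk bundle. On each copy $\Gamma$ acts by the orientation character of the bundle, so $\Gamma^2$ acts trivially. The claim follows by induction on $j$.

\smallskip
\textbf{Step 2:} $H_*(\tilde L/\Lambda)\in\mathcal N$. The pullback of $\mathcal E$ to $\tilde M$ is equivariantly homotopy equivalent to the preimage of $L$ in $\tilde M$, which has $\tilde L/\Lambda$ as a $\Gamma$-invariant component. The Serre spectral sequence of this pullback is $\pi_1(M)$-equivariant, with second page $H_i(\tilde M;H_j(F))$ carrying the diagonal action. Since $M$ is nilpotent, $H_i(\tilde M)\in\mathcal N$. By Step 1 and the Universal Coefficient Theorem, the second page lies in $\mathcal N$, and hence so does the limit.

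\smallskip
\textbf{Step 3:} $H_j(\tilde L)\in\mathcal N$ for all $j$. Consider the spectral sequence
\[
H_i(\Lambda;H_j(\tilde L))\Longrightarrow H_{i+j}(\tilde L/\Lambda).
\]
Since $\Gamma^2$ commutes with $\Lambda$, it acts on the second page through the coefficients alone. Suppose that the claim holds in degrees less than $j$. Then the rows below the $j$-th one lie in $\mathcal N$, and Step 2 gives $H_0(\Lambda;V)\in\mathcal N$, where $V=H_j(\tilde L)$. Let $I$ be the augmentation ideal of $\Z\Lambda$. As a $\Gamma^2$-module, each $I^nV/I^{n+1}V$ is a quotient of a direct sum of copies of $V/IV=H_0(\Lambda;V)$. Since $I^nV=0$ for large $n$, we get $V\in\mathcal N$.

\smallskip
To conclude, the group ring of the finitely generated nilpotent group $\Gamma^2$ is Noetherian, and $\tilde L/\Gamma^2$ is compact. So each $H_j(\tilde L)$ is a finitely generated module in $\mathcal N$, and $\Gamma^2$ acts nilpotently on it.
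\end{proof}

\begin{proof}[Proof of Theorem \ref{main:nilpotent}]
Lifting $\fol$ to a finite cover of $M$ replaces the leaves by finite covers, so we may assume that $M$ is nilpotent. Let $L$ be any leaf, and let $P\to L_0\stackrel{p}{\to}L$ and $H$ be as in Section \ref{SS:slice}. Define
\[
\Gamma'=p_*\big(\pi_1(L_0)^2\big)\cap\ker\big(\pi_1(L)\to\pi_1(BH)\big).
\]
This group has finite index in $\pi_1(L)$, because $H$ and the fibers of $p$ are compact. By Proposition \ref{P:nilpotent}, it is nilpotent and acts nilpotently on $p_*\pi_n(L_0)$ for $n\geq2$.

On the other hand, the cokernel of $\pi_n(P)\to\pi_n(L)$ embeds equivariantly in $\pi_n(BH)$, on which $\Gamma'$ acts trivially. This cokernel surjects onto $\pi_n(L)/p_*\pi_n(L_0)$. Therefore $\Gamma'$ acts nilpotently on $\pi_n(L)$, and $\tilde L/\Gamma'$ is a nilpotent space.
\end{proof}

\appendix

\section{Structure of elliptic Hopf algebras}\label{A:elliptic}

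We prove Proposition \ref{P:elliptic} here, because Lemma \ref{L:union} depends on the precise degrees in its statement.

\begin{proof}[Proof of Proposition \ref{P:elliptic}]
Let $G_1=\bigoplus_j(G^+)^j/(G^+)^{j+1}$. This Hopf algebra has the same Hilbert series as $G$. It is generated by the finite dimensional space of primitives $\mathfrak h_1=G^+/(G^+)^2$, say in degrees at most $d$. Put $\mathfrak h_{j+1}=[\mathfrak h_1,\mathfrak h_j]$. If no $\mathfrak h_j$ were zero, then for each $m$ we would find $m$ linearly independent primitives of degree at most $dm$. As in (H3), this would give $\dim G_{\leq dm^2}\geq2^m$, against the hypothesis. So $\mathfrak h=\bigoplus\mathfrak h_j$ is a finite dimensional space of primitives, closed under graded commutators.

Filter $G_1$ by the spans of the products of at most $n$ elements of $\mathfrak h$. The associated graded Hopf algebra $G_2$ is finitely generated and graded commutative. By Borel's Theorem \cite[Theorem 7.11]{MM65}, it is isomorphic as an algebra to
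\[
\kk[x_1,\ldots,x_r]\otimes\bigotimes_{j=1}^{s}\kk[u_j]/(u_j^{n_j}).
\]
This proves (2), with $d_i=|x_i|$. It also proves (1), since the Noetherian property passes from $G_2$ to $G_1$ and then to $G$.

The displayed algebra is Gorenstein: $\Ext_{G_2}(\kk,G_2)$ is one dimensional, of cohomological degree $r$ and internal degree
\[
\sum_j(n_j-1)|u_j|-\sum_i d_i=a(G).
\]
A resolution of $\kk$ by finitely generated free $G_2$-modules, homogeneous for the filtration degree, lifts to a filtered resolution over $G_1$. This yields a spectral sequence from $\Ext_{G_2}(\kk,G_2)$ to $\Ext_{G_1}(\kk,G_1)$. It converges because the filtration is finite in each bidegree, and it collapses because its first page is one dimensional. The same argument takes us from $G_1$ to $G$. Finally, $\Tor^G(\kk,G^\#)$ is the graded dual of $\Ext_G(\kk,G)$, which proves (3).
\end{proof}

\end{document}
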